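# Generic 3-manifolds do not embed in surface bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glue two compact 3-manifolds along compressible boundary components of genus $g\ge2$ by a random mapping class. We prove that, outside an event of exponentially small probability, the result does not embed in any 3-manifold that fibers over the circle. In particular it does not fiber, and none of its Dehn fillings fibers. This proves two conjectures of Dunfield and D. Thurston about tunnel number one manifolds, and extends them to every genus and any number of boundary components. It also covers closed manifolds obtained by random Torelli gluings.

## 1. Introduction

All manifolds are orientable. A compact 3-manifold is *fibered* if it is a surface bundle over the circle. A random closed Heegaard splitting is a rational homology sphere [DW], so it fails to fiber for a trivial reason. The real question, posed in [DT, Question 1.1], is how common fibering is when $b_1>0$.

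### Previous results

For the Dehn fillings of a fixed manifold, Ni and Wang [NW] proved that if $M$ is irreducible and $\partial M$ is an incompressible torus, then the fibered slopes have only finitely many accumulation points. Leininger, Minsky, Souto and Taylor [LMST] described the sufficiently long fibered fillings of a fixed hyperbolic manifold.

For random manifolds, the best result is due to Dunfield and D. Thurston [DT]. They attach a 2-handle to a genus two handlebody along a curve chosen at random from a certain region in Dehn–Thurston coordinates. They prove that the probability of fibering tends to zero, and they make two conjectures.

* **[DT, Conjecture 1.2]** The same holds when the curve is produced by a random walk on the mapping class group.
* **[DT, Conjecture 2.7]** There is an open set of full measure in $\mathcal{PML}$ in which no nonseparating curve gives a fibered manifold.

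They also predict that fibering has probability zero in higher Heegaard genus. They note that their method, which rests on Brown's criterion for one-relator groups, does not apply there. We know of no later progress on these questions.

### New results

Let $\Sigma$ be a closed surface of genus $g\ge2$, with mapping class group $\mathrm{Mod}$ and space of projective measured laminations $\mathcal{PML}$. A *curve* on $\Sigma$ is an essential simple closed curve unless we say otherwise. For curves $a,b$, let $X(a,b)$ be $\Sigma\times[0,1]$ with 2-handles attached along $a\times\{0\}$ and $b\times\{1\}$.

**Theorem A.** *There are nonempty open sets $\mathcal U^-,\mathcal U^+\subset\mathcal{PML}$ such that, for all curves $a\in\mathcal U^-$ and $b\in\mathcal U^+$, the manifold $X(a,b)$ embeds in no fibered 3-manifold.*

**Theorem B.** *Let $\nu$ be a probability measure on $\mathrm{Mod}$. Suppose the semigroup generated by its support contains an infinite normal subgroup of $\mathrm{Mod}$. Let $w_n$ be the random walk driven by $\nu$. For all curves $a,b$ there are $A,\kappa>0$ such that*
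$$\mathbb P\big[X(a,w_nb)\text{ embeds in a fibered 3-manifold}\big]\le Ae^{-\kappa n}.$$

**Theorem C.** *For every curve $a$ there is an open set $\Omega_a\subset\mathcal{PML}$ of full Lebesgue measure such that $X(a,b)$ embeds in no fibered 3-manifold whenever $b$ is a component of a multicurve in $\Omega_a$. Among the multicurves of a fixed topological type and hyperbolic length at most $R$, the proportion lying in $\Omega_a$ tends to $1$ as $R\to\infty$.*

To apply these, let $V$ and $W$ be compact 3-manifolds, each with a compressible boundary component identified with $\Sigma$. If $a$ bounds a disc in $V$ and $b$ bounds a disc in $W$, then $V\cup_wW$ contains $X(a,wb)$. We obtain the following.

1. Both conjectures of [DT] hold, the first with an exponential rate. So do their analogues in every genus.
2. Take a random Heegaard splitting of two nontrivial compression bodies with any number of torus boundary components. With probability exponentially close to $1$, **no** Dehn filling of it, partial or complete, is fibered. Thus the sparse set of Ni and Wang is generically empty.
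3. Reglue the genus $g$ splitting of $\#_g(S^1\times S^2)$ by a random walk on the Torelli group, or on any term of the Johnson filtration. The resulting closed manifold has $b_1=g$, and it fibers with exponentially small probability.

### Method

As in [DT], we find a local pattern that prevents fibering, and show that it almost always occurs. Our pattern is a long segment of the axis of a pseudo-Anosov map $h$ that acts trivially on the mod 2 homology of every infinite cyclic cover of $\Sigma$.

A fiber crossing this pattern must gain a definite amount of topology in each period of $h$. Mod 2 homology cannot see the periods, and this bounds the topology between any two slices of the fiber that are close to a standard position. The main difficulty is that the slices might all be very complicated. We rule this out by a dimension count in $L^2$-homology (Lemma 5.4).

The slicing argument follows Hartshorn [Ha]. Comparing hypersurfaces through their lifts to a cyclic cover goes back to Kakimizu [Ka]; see [Ir] for multicurves. The link between tautness and $L^2$-acyclicity appears in [He].

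## 2. Position along an axis

The curve graph $\mathcal C$ of $\Sigma$ is hyperbolic, and pseudo-Anosov maps act on it loxodromically [MM1]. Fix a vertex $o$. For a pseudo-Anosov map $k$ with repelling and attracting laminations $\lambda_k^-$ and $\lambda_k^+$, put
$$r_k(\mu)=\log\frac{i(\mu,\lambda_k^-)}{i(\mu,\lambda_k^+)}.$$
This is a continuous function $\mathcal{PML}\to[-\infty,\infty]$. It takes the value $\pm\infty$ only at $\lambda_k^\pm$, so the sets $\{\pm r_k>R\}$ form neighborhood bases at these points. Also $r_k(k\mu)=r_k(\mu)+T_k$ for a constant $T_k>0$.

**Lemma 2.1.** *There is $C_k$ such that the following hold for every geodesic $[x,y]$ in $\mathcal C$.*

1. *If $x$ and $y$ are disjoint, then $|r_k(x)-r_k(y)|\le C_k$.*
2. *We have $\operatorname{diam}r_k([x,y])\le|r_k(x)-r_k(y)|+C_k$.*
3. *If $r_k(x)+C_k\le jT_k\le r_k(y)-C_k$, then $[x,y]$ passes within $C_k$ of $k^jo$.*

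*Proof.* Let $\pi(x)$ be the least $j$ minimizing $d(x,k^jo)$. A sequence of curves converging to $\lambda_k^\pm$ in $\mathcal{PML}$ converges to the corresponding endpoint of the quasi-geodesic $(k^jo)$, by [Kl]. Hence $r_k$ is bounded on $\pi^{-1}(0)$. By equivariance, $r_k-T_k\pi$ is bounded. The three statements are now standard properties of nearest-point projection to a quasi-geodesic in a hyperbolic space. ∎

A *disc set* is the set of curves that bound discs in some given compact 3-manifold having $\Sigma$ as a boundary component. Compressing $\Sigma$ maximally shows that it is the disc set of a compression body. We use two known results:

* Disc sets are uniformly quasiconvex in $\mathcal C$ [MM2].
* Some pseudo-Anosov map acts loxodromically on the graph obtained from $\mathcal C$ by coning off all disc sets [MS].

**Lemma 2.2.** *Every nonempty open set $\mathcal O\subset\mathcal{PML}$ contains a nonempty open set $\mathcal U$ such that every disc set meeting $\mathcal U$ is contained in $\mathcal O$.*

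*Proof.* Take $k$ loxodromic on the coned-off graph. Since $\mathrm{Mod}$ acts minimally on $\mathcal{PML}$, we may conjugate $k$ so that $\lambda_k^+\in\mathcal O$.

Let $x,y$ lie in one disc set. By quasiconvexity, all the points $k^jo$ in Lemma 2.1(3) are uniformly close to that disc set. They therefore have uniformly bounded diameter in the coned-off graph, so there are boundedly many of them. Thus $|r_k(x)-r_k(y)|\le C'$, with $C'$ independent of the disc set.

Choose $R$ with $\{r_k>R\}\subset\mathcal O$, and let $\mathcal U=\{r_k>R+C'\}$. ∎

## 3. Height functions

Fix a hyperbolic metric on $\Sigma$ and standard generators $\alpha_1,\dots,\alpha_{2g}$ of $\pi_1\Sigma$. Fix two separating curves that fill $\Sigma$, with Dehn twists $\tau_1,\tau_2$. Then
$$h_0=\tau_1^2\tau_2^{-2}$$
is pseudo-Anosov, by Thurston's construction [FM, §14.1]. Write $r=r_{h_0}$ and $\lambda^\pm=\lambda_{h_0}^\pm$.

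Let $\phi:\pi_1\Sigma\to\mathbb Z$ be an epimorphism and put $\|\phi\|=\max_i|\phi(\alpha_i)|$. Let $\tilde\Sigma$ be the corresponding cyclic cover, with deck generator $t$. **All constants in this section are independent of $\phi$.**

A *height function* $f$ consists of a simple geodesic multicurve $\gamma(f)\subset\Sigma$ and a locally constant integer function on the complement of its preimage in $\tilde\Sigma$. We require that $f\circ t=f+1$, and that $f$ has a nonzero jump across each geodesic. The absolute value of the jump is the *weight* of that geodesic. Let $\operatorname{wt}(f)$ be the total weight of $\gamma(f)$, and let $\ell(f)$ be its weighted length.

The *pieces* of $f$ are the closures of the complementary regions in $\tilde\Sigma$. They are compact surfaces with geodesic boundary. The pieces on which $f$ takes a given value have total Euler characteristic $2-2g$. Symbols such as $\{f\ge s\}$ and $\{f<s\}$ denote unions of pieces. We also regard $f$ as a function on $\mathbb H^2$.

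An equivariant function that jumps along a non-geodesic multicurve can be *tightened* to a height function. Discard the trivial curves, isotope the others to geodesics, and add the signed jumps of parallel curves.

The difference of two height functions descends to $\Sigma$. Put
$$\rho(f,f')=\max(f-f').$$

We will use the following observation. The closed complementary regions in $\mathbb H^2$ are convex hulls of Cantor sets.

> $(\ast)$ Two such regions have overlapping interiors if and only if some pair of points in the first Cantor set links some pair in the second.

Indeed, a generic point of the overlap lies inside an ideal triangle of each region. Since Cantor sets are perfect, we can take the six vertices to be distinct, and then two sides cross. The converse is clear.

**Lemma 3.1.** *There are positive integers $B\ge C_{h_0}$ and $C$ with the following property. Let $f,f'$ be height functions. Suppose $r\le-B$ on all components of one of $\gamma(f),\gamma(f')$, and $r\ge B$ on all components of the other. Then:*

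1. *$\rho(f,f')\ge\rho(f,c)+\rho(c,f')-C\ell(c)$ for every height function $c$;*
2. *$\rho(f,f')+\rho(f',f)\ge\|\phi\|/C$.*

*Proof.* (1) We first claim that, for large $B$, if $\gamma^\pm$ are simple closed geodesics with $\pm r(\gamma^\pm)\ge B$, then every geodesic path of length $B$ along $\gamma^-$ crosses every such path along $\gamma^+$.

If not, let $B\to\infty$ and take limits of the paths. We get complete geodesics $l^\pm$ that do not cross each other, such that $l^\pm$ does not cross $\lambda^\pm$. Since $\lambda^\pm$ is minimal and filling, $l^\pm$ is a leaf or a diagonal of a complementary polygon, and it accumulates on all of $\lambda^\pm$. This is impossible, because $\lambda^-$ crosses $\lambda^+$.

Now choose $x,y\in\mathbb H^2$ maximizing $f-c$ and $c-f'$ respectively. Within distance $\operatorname{diam}\Sigma$ of $x$ there is a boundary geodesic of the $f$-region containing $x$. The same holds for $y$ and $f'$. By the claim, after moving $y$ by a deck transformation, these two geodesics cross and $d(x,y)$ is uniformly bounded. The two regions then overlap, so
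$$\rho(f,f')\ge f(x)-f'(y)=\rho(f,c)+\rho(c,f')+c(x)-c(y).$$
A geodesic segment of bounded length crosses $\gamma(c)$ with total weight at most a constant times $\ell(c)$. This bounds $|c(x)-c(y)|$ and proves (1).

(2) Each generator $\alpha_i$ is represented by a path that alternately follows leaves of the two invariant foliations of $h_0$. So there are leaves
$$l_0,\ l_1,\ \dots,\ l_{2m}=\alpha_il_0$$
in $\mathbb H^2$, belonging alternately to the lifts of $\lambda^-$ and $\lambda^+$, with consecutive leaves crossing. Crossing is an open condition. So for large $B$ there is such a chain, with the same $m$, made of lifts of the two multicurves.

By symmetry, assume the even leaves belong to $\gamma(f)$. Choose a side of each leaf, compatibly for $l_0$ and $l_{2m}$. Let $v_j$ be the value on that side of $f$ if $j$ is even, and of $f'$ if $j$ is odd. Each $v_{2j}-v_{2j\pm1}$ is a value of $f-f'$. Therefore
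$$|\phi(\alpha_i)|=|v_{2m}-v_0|\le m\big(\rho(f,f')+\rho(f',f)\big).\qquad∎$$

Fix a positive power $h$ of $h_0$ whose translation $T=r\circ h-r$ satisfies $T\ge4B$.

Let $H=H_1(\tilde\Sigma;\mathbb F_2)$. A separating curve lifts to closed curves in $\tilde\Sigma$. So $\tau_i^2$ lifts to a locally finite product of squared twists, which commutes with $t$ and acts trivially on $H$. Hence $h$ has a lift $\tilde h$ with these two properties.

Let $hf$ be the tightening of $f\circ\tilde h^{-1}$. By $(\ast)$, we have $\rho(hf,hf')=\rho(f,f')$. Say that a subsurface *carries* a class in $H$ if it contains a representing cycle. Then
$$\{f\ge s\}\text{ and }\{hf\ge s\}\text{ carry the same classes, as do }\{f<s\}\text{ and }\{hf<s\}.\tag{3.1}$$

Put $N_0=8g-7$.

**Lemma 3.2.** *There is a positive integer $C_1$ such that every $\phi$ has a height function $c$ with*
$$\operatorname{wt}(c)\le C_1\|\phi\|,\qquad C\ell(h^{-j}c)\le C_1\|\phi\|\quad(0\le j<N_0).$$

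*Proof.* Write the Poincaré dual of $\phi$ in a fixed basis of curves, resolve the crossings, and tighten. The weighted length of the result is $O(\|\phi\|)$, and hence so is its total weight. Each of the finitely many maps $h^{-j}$ multiplies lengths by a bounded factor. ∎

**Lemma 3.3.** *Let $Y\subset\tilde\Sigma$ be a properly embedded subsurface with compact boundary, each component of which has at most one end. If $e\in H$ has zero mod 2 intersection with every cycle in $Y$, then the closure of $\tilde\Sigma\setminus Y$ carries $e$.*

*Proof.* Represent $e$ by a compact 1-manifold transverse to $\partial Y$. By hypothesis, its complementary regions in $Y$ have a checkerboard coloring. We can make all unbounded regions white. Now add the boundary of the black regions to the cycle. ∎

## 4. Height functions as subspaces

The group $K=\pi_1\tilde\Sigma$ is free. Let $\mathcal N(K)$ be its von Neumann algebra and $\mathcal U(K)$ the algebra of affiliated operators. We use the following facts; see [Li] and [Lü, Chapters 6, 8, 10].

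* The division closure $\mathbb D$ of $\mathbb CK$ in $\mathcal U(K)$ is a skew field. Automorphisms of $K$ extend to $\mathbb D$.
* For a space or pair mapping to $\tilde\Sigma$, write $\mathcal H_*$ for homology with local coefficients in $\mathbb D$. For finite pairs, $\dim_{\mathbb D}\mathcal H_i$ is the $i$-th $L^2$-Betti number of the induced $K$-cover.
* $L^2$-Betti numbers are invariant under induction. So if all components are $\pi_1$-injective, they may be computed using any other group into which the fundamental groups inject.

In particular, $\mathcal H_*$ vanishes on essential circles. A compact $\pi_1$-injective surface $Q$ with no closed or disc components has $\mathcal H_0(Q)=\mathcal H_2(Q)=0$ and $\dim\mathcal H_1(Q)=-\chi(Q)$.

Put $E=\mathcal H_1(\tilde\Sigma)$. A lift of $t$ to $\mathbb H^2$ induces a semilinear bijection of $E$, also written $t$. For any height function $f$, Mayer–Vietoris gives $E=\bigoplus_Q\mathcal H_1(Q)$, summed over the pieces of $f$. Define
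$$E(f)=\mathcal H_1(\{f\ge0\})\subset E.$$
Then $t^sE(f)=E(f-s)$. For $s\ge0$ this is a subspace of $E(f)$, and
$$\dim E(f)/t^sE(f)=(2g-2)s.\tag{4.1}$$

**Lemma 4.1.** *We have $t^sE(f)\subset E(f')$ if and only if $s\ge\rho(f,f')$.*

*Proof.* It suffices to show that $E(f)\subset E(f')$ if and only if $f\le f'$. One direction is clear. For the other, suppose that $E(f)\subset E(f')$ but $f>f'$ somewhere. After translating by a power of $t$, we find pieces $Q$ of $f$ and $Q'$ of $f'$ with overlapping interiors and $f(Q)\ge0>f'(Q')$.

Choose roses $\Gamma\subset\operatorname{int}Q$ and $\Gamma'\subset\operatorname{int}Q'$ that are spines and are in general position. Let $\hat\Gamma,\hat\Gamma'$ be their full preimages in $\mathbb H^2$. Consider the maps of finitely generated free $\mathbb ZK$-modules
$$\partial:C_1(\hat\Gamma)\to C_0(\hat\Gamma),\qquad\delta:C_c^0(\hat\Gamma')\to C_c^1(\hat\Gamma'),\qquad J:C_1(\hat\Gamma)\to C_c^1(\hat\Gamma'),$$
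where $J$ records signed intersections.

Intersection with $\hat\Gamma'$ defines a map from $E$ to the cokernel of $\delta$ over $\mathbb D$. It kills $E(f')$, since $\{f'\ge0\}$ misses $\Gamma'$. It therefore kills $\mathcal H_1(Q)$. So over $\mathbb D$ we have $J(\ker\partial)\subset\operatorname{im}\delta$. Linear algebra gives
$$J=\xi\partial+\delta\eta$$
for some matrices $\xi,\eta$ over $\mathbb D\subset\mathcal U(K)$.

Let $p,p'$ be the orthogonal projections onto the $\ell^2$-cycles of $\hat\Gamma$ and $\hat\Gamma'$. These are matrices over $\mathcal N(K)$ with $\partial p=0$ and $p'\delta=0$. Hence $p'Jp=0$. In other words, every $\ell^2$-cycle on $\hat\Gamma$ has zero intersection number with every $\ell^2$-cycle on $\hat\Gamma'$.

On the other hand, by $(\ast)$ there are lines in $\hat\Gamma$ and $\hat\Gamma'$ with linked endpoints. The components of these graphs are regular trees of valence at least four. Send a unit flow along a long segment of the first line. Continue it beyond both ends of the segment by dividing it equally among the onward edges at each vertex. The result is an $\ell^2$-cycle. Do the same with the second line.

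If the segments are long enough, the four branching tails lie in small disjoint neighborhoods of the four endpoints, and each misses the other line. The two cycles then have the same intersection number as the two lines, namely $\pm1$. This is a contradiction. ∎

Suppose $n=\rho(f,f')\ge1$. By the lemma there is $v\in E(f)$ with
$$t^{n-1}v\notin E(f'),\qquad t^sv\in E(f')\text{ for all }s\ge n.\tag{4.2}$$
The vectors $v,tv,\dots,t^{n-1}v$ are independent modulo $E(f')$. To see this, apply to a supposed relation the power of $t$ that moves its lowest term to degree $n-1$. Thus, in all cases,
$$\dim\big(E(f)+E(f')\big)/E(f')\ge\rho(f,f').\tag{4.3}$$

## 5. Proof of Theorem A

Set
$$N=2N_0+92(g-1)CC_1,\qquad\mathcal O^-=\{r<-T\},\qquad\mathcal O^+=\{r>NT\}.$$
Let $\mathcal U^\pm\subset\mathcal O^\pm$ be given by Lemma 2.2. Take curves $a\in\mathcal U^-$ and $b\in\mathcal U^+$, and put $X=X(a,b)$.

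For any embedding of $X$ in a closed 3-manifold, let $\mathcal D^\pm$ be the disc sets of the two sides of $\Sigma$. They contain $a$ and $b$ respectively, so
$$\mathcal D^-\subset\mathcal O^-,\qquad\mathcal D^+\subset\mathcal O^+.\tag{5.1}$$

Suppose, for a contradiction, that $X$ embeds in a fibered manifold $M$. Doubling if necessary, we may assume that $M$ is closed, with connected fiber $F$. Let $\phi:\pi_1\Sigma\to\mathbb Z$ be induced by the fibration.

### Step 1. We may assume that $\phi$ is onto

If $\phi=0$, then $X$ lifts to $F\times\mathbb R$, so it embeds in $S^3$. Apply (5.1) to this embedding. By Lemma 2.1(1), no compressing disc on one side of $\Sigma$ is disjoint from a compressing disc on the other.

Compress $\Sigma$ maximally on both sides, obtaining two compression bodies in $S^3$. The boundary of their union is incompressible to the outside by maximality. It is incompressible to the inside because a manifold with a strongly irreducible Heegaard splitting has incompressible boundary [CG]. So this boundary is empty. Then $\Sigma$ is a strongly irreducible Heegaard surface of $S^3$ of genus at least two, contradicting [W2].

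So $\phi$ has image $d\mathbb Z$ for some $d\ge1$. Lifting $X$ to the $d$-fold cyclic cover of $M$, we may assume that $\phi$ is onto.

### Step 2. Slicing the fiber

Isotope $F$ off the core discs of the two 2-handles. Arrange that the projection of $F\cap(\Sigma\times[0,1])$ to $[0,1]$ is Morse with distinct critical values. Choose regular values $0=u_0<\dots<u_m=1$ with at most one critical value between consecutive ones.

Every regular level is dual to $\phi\ne0$, so it contains a curve that is essential in $\Sigma$. Essential curves in the same or consecutive levels have disjoint representatives, since the levels differ by at most one birth, death or oriented saddle move. Level $0$ misses $a$, and level $1$ misses $b$.

For $0\le j\le N$, let $s_j$ be the first $u_i$ at which some essential curve has $r\ge(j-\frac12)T$. Put $\Sigma_j=\Sigma\times\{s_j\}$ and $\gamma_j=F\cap\Sigma_j$. By Lemma 2.1(1) and $T\ge4B$, these levels exist, $0<s_0<\dots<s_N$, and
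$$\big|r-(j-\tfrac12)T\big|\le B\quad\text{on every essential component of }\gamma_j.\tag{5.2}$$
A curve disjoint from such a component has $-T\le r\le NT$. By (5.1),
$$\text{no curve disjoint from an essential component of }\gamma_j\text{ lies in }\mathcal D^-\cup\mathcal D^+.\tag{5.3}$$

It follows that a component of $\gamma_j$ that is essential in $\Sigma_j$ is essential in $F$. Otherwise an innermost such curve in $F$ would, after disc surgeries, bound a compressing disc for $\Sigma_j$. In particular $F$ is not a sphere, so $M$ is irreducible.

We now simplify the intersection by two kinds of isotopy of $F$.

* If $\gamma_j$ has a trivial component, take an innermost one in $\Sigma_j$. Remove it by the usual isotopy across a ball.
* Suppose two adjacent parallel components of $\gamma_j$ have opposite coorientations. The annulus between them is incompressible in $M$ cut along $F$, which is $F\times I$. Both of its boundary curves lie on the same end, so it is parallel into $F$ [W1, §3]. Push $F$ across the region of parallelism.

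Each move deletes curves from $\bigcup_j\gamma_j$ and creates none. So we may assume that all components of each $\gamma_j$ are essential in both surfaces, and that parallel components are coherently cooriented. Properties (5.2) and (5.3) persist. We carry the whole fibration along with these isotopies.

Let $\tilde M=F\times\mathbb R$ be the infinite cyclic cover. Let $\theta$ be its real coordinate, so that $\theta\circ t=\theta+1$ and the lifts of $F$ are the integer levels. Let $f_j$ be the tightening of $\lfloor\theta\rfloor$ on $\tilde\Sigma_j$. By coherence, $\operatorname{wt}(f_j)$ is the number of components of $\gamma_j$. For integers $s$, there are isotopies of subsurfaces
$$\{f_j\ge s\}\simeq\tilde\Sigma_j\cap\{\theta\ge s\},\qquad\{f_j<s\}\simeq\tilde\Sigma_j\cap\{\theta\le s\}.$$

The situation has a symmetry that we call *reversal*. It replaces $\theta,\phi,t,f$ by $-\theta,-\phi,t^{-1},-1-f$, and it exchanges the two arguments of $\rho$.

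Take $c$ from Lemma 3.2, and put
$$L=C_1\|\phi\|,\qquad c_m=h^mc.$$
By (5.2), Lemma 3.1 applies to the pair $h^{-j}f_j,\ h^{-j}f_{j+1}$, in either order. Hence, for $0\le j<N$,
$$\rho(f_{j+1},f_j)+\rho(f_j,f_{j+1})\ge\|\phi\|/C.\tag{5.4}$$
If moreover $m\le j<m+N_0$, then
$$\begin{aligned}\rho(f_{j+1},f_j)&\ge\rho(f_{j+1},c_m)+\rho(c_m,f_j)-L,\\ \rho(f_j,f_{j+1})&\ge\rho(f_j,c_m)+\rho(c_m,f_{j+1})-L.\end{aligned}\tag{5.5}$$
These statements are unaffected by adding an integer to $c$.

### Step 3. Normalizing $c$

We use the following linking principle.

> **(Link)** Let $S$ be a compact mod 2 two-chain in $\tilde M$, and let $z$ be a compact mod 2 one-cycle. If $z$ and $\partial S$ lie strictly on opposite sides of a level of $\theta$, then $z\cdot S=0$.

This holds because $z$ can be translated to infinity in $F\times\mathbb R$ without meeting $\partial S$.

**Lemma 5.1.** *After adding an integer to $c$, we have $\rho(f_j,c_m)\ge0$ and $\rho(c_m,f_j)\ge0$ for all $j$ and $m$.*

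*Proof.* We first find a class $e\in H$ with two properties:

* it pairs nontrivially with some class in $H$;
* it has a representative in $\tilde\Sigma\times\{0\}$ that bounds a compact chain missing $\tilde\Sigma\times(0,1)$.

Suppose $\phi$ is nonzero on every component of $\Sigma\setminus a$. Then the preimage of $\Sigma\setminus a$ has finitely many components, so a lift $\tilde a$ and one of its translates border the same components. Thus $\tilde a$ is nonseparating, and we take $e=[\tilde a]$.

Otherwise some component of $\Sigma\setminus a$ lifts. It has positive genus. Capping it off gives a closed component $Y$ of $\partial\tilde X$, where $\tilde X\subset\tilde M$ is the preimage of $X$. The surface $Y$ separates $F\times\mathbb R$. Since $\tilde X$ is connected and runs out both ends, the other side of $Y$ is compact. Some nonzero class in $H_1(Y;\mathbb F_2)$ dies in that compact side. This class and a dual class can both be represented in $\tilde\Sigma\times\{0\}$, which gives $e$.

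For a height function $f$, define
$$\operatorname{lo}(f)=\max\{s:\{f\ge s\}\text{ carries }e\},\qquad\operatorname{hi}(f)=\min\{s:\{f<s\}\text{ carries }e\}.$$
These are finite, because $e$ pairs nontrivially with a compact cycle. Both are monotone in $f$ and commute with adding constants. By (3.1), both are invariant under $h$. So the integers
$$p_j=\operatorname{lo}(f_j)-\operatorname{lo}(c),\qquad q_j=\operatorname{hi}(f_j)-\operatorname{hi}(c)$$
lie in $[-\rho(c_m,f_j),\ \rho(f_j,c_m)]$ for every $m$.

Let $i<j$, and suppose $e$ is represented by a cycle $\zeta\subset\tilde\Sigma_j\cap\{\theta>s\}$. Then $\zeta=\partial S$, where $S$ consists of a chain in $\tilde\Sigma\times[0,s_j]$ and a chain missing $\tilde\Sigma\times(0,1)$. For every cycle $z\subset\tilde\Sigma_i\cap\{\theta<s\}$, (Link) gives $[z]\cdot e=z\cdot S=0$. By Lemma 3.3, $\{f_i\ge s\}$ carries $e$. Thus $p_i\ge p_j$. By reversal, $q_i\le q_j$.

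Consequently the closed intervals with endpoints $p_j,q_j$ intersect pairwise. They therefore share an integer. Add this integer to $c$. ∎

### Step 4. Two consequences of $L^2$-homology

For $i\le j$, put
$$P_{ij}=\tilde\Sigma\times[s_i,s_j],\qquad U_{ij}=P_{ij}\cap\{\theta\ge0\},\qquad G_{ij}=P_{ij}\cap\{\theta=0\}.$$
We identify $\mathcal H_1(P_{ij})$ with $E$. The image of $\mathcal H_1(U_{jj})$ is $E(f_j)$. For $i<j$, the surface $G_{ij}$ is a proper subsurface of the connected fiber, with essential boundary. So it is $\pi_1$-injective and has no closed or disc components.

**Lemma 5.2.** *For $i<j$ we have $-\chi(G_{ij})\ge(j-i)\|\phi\|/(2C)$.*

*Proof.* By additivity we may assume $j=i+1$. Cut the pair $(P_{ij},\tilde\Sigma_i)$ along $\theta=0$. This pair has zero homology, so Mayer–Vietoris shows that $\mathcal H_1(U_{ij},U_{ii})$ is a direct summand of $\mathcal H_1(G_{ij},G_{ii})$. The latter has dimension $-\chi(G_{ij})$.

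Hence the image of $\mathcal H_1(U_{ij})$ in $E$ contains $E(f_i)$ with codimension at most $-\chi(G_{ij})$. It also contains $E(f_j)$. By (4.3), $\rho(f_j,f_i)\le-\chi(G_{ij})$. By reversal, the same bound holds for $\rho(f_i,f_j)$. Now apply (5.4). ∎

Let $A_j\subset E$ be the image of $\mathcal H_1(U_{0j})$. Clearly
$$E(f_j)\subset A_j\subset A_{j+1},\qquad tA_j\subset A_j.$$

**Lemma 5.3.** *For $j<N$ we have $A_j\cap E(f_{j+1})\subset E(f_j)$.*

*Proof.* Write $P=P_{0N}$ and $U=U_{0N}$. It suffices to show that $\mathcal H_1(U)\to E$ is injective. Indeed, an element of $A_j\cap E(f_{j+1})$ comes from both $\mathcal H_1(U_{0j})$ and $\mathcal H_1(U_{jN})$. By injectivity the two classes agree in $\mathcal H_1(U)$. By Mayer–Vietoris they then come from $\mathcal H_1(U_{jj})$.

Consider the slab $F\times[-1,0]$. Let $Z$ be its intersection with $P$, let $Z'$ be the closure of the rest, and let $Y=Z\cap Z'$. A subscript $+$ denotes intersection with $F\times\{0\}$.

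The components of $Z$ are $\pi_1$-injective in $P$, because they are cut out by $\pi_1$-injective surfaces. We claim that they are also $\pi_1$-injective in the slab. The components of $Y$ are essential subsurfaces of $\tilde\Sigma_0$ and $\tilde\Sigma_N$, so they are $\pi_1$-injective in $Z$. If one failed to be $\pi_1$-injective in $Z'$, the loop theorem would give a compressing disc. The interior of the slab embeds in $M$, so this would yield a curve of $\mathcal D^-\cup\mathcal D^+$ disjoint from $\gamma_0$ or $\gamma_N$. That contradicts (5.3). The claim now follows from van Kampen's theorem.

By induction invariance, $\dim\mathcal H_2(Z,Z_+)$ equals $b_2^{(2)}(Z,Z_+)$ computed over the group $\pi_1F$. Over this group, $b_2^{(2)}(Y,Y_+)=0$, because $Y$ has no closed components and $Y_+$ consists of essential circles. The slab deformation retracts to $F\times\{0\}$. So Mayer–Vietoris gives
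$$b_2^{(2)}(Z,Z_+)+b_2^{(2)}(Z',Z'_+)=b_2^{(2)}(Y,Y_+)=0.$$

By excision, $\mathcal H_2(t^{-1}U,U)=0$. Thus $\mathcal H_1(U)\to\mathcal H_1(t^{-1}U)$ is injective. Translating and passing to the union $P=\bigcup_nt^{-n}U$ finishes the proof. ∎

### Step 5. Finding slices in standard position

**Lemma 5.4.** *For each $m$ with $0\le m\le N-N_0$, there is $j\in[m,m+N_0)$ such that $|f_j-c_m|<2L$ everywhere.*

*Proof.* Put $\Lambda=E(c_m)$ and
$$W_j=(A_j\cap\Lambda)+t^{2L}\Lambda.$$
These subspaces increase with $j$ and lie between $t^{2L}\Lambda$ and $\Lambda$. By (4.1), $\dim\Lambda/t^{2L}\Lambda=(4g-4)L$.

*Claim. If $m\le j<m+N_0$ and $\rho(c_m,f_j)\ge2L$, then $\dim W_{j+1}/W_j\ge L$.*

Write
$$p=\rho(f_{j+1},c_m),\qquad q=\rho(c_m,f_j),\qquad n=\rho(f_{j+1},f_j).$$
We have $p\ge0$ by Lemma 5.1, and $q\ge2L$ by assumption. By (5.5), $n\ge p+q-L\ge1$. Lemma 4.1 gives
$$t^pE(f_{j+1})\subset\Lambda,\qquad t^q\Lambda\subset E(f_j)\subset A_j.$$
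Choose $v\in E(f_{j+1})$ as in (4.2), with $f=f_{j+1}$ and $f'=f_j$. Then $t^sv\in A_j$ for all $s\ge n$. By Lemma 5.3, $t^{n-1}v\notin A_j$.

Since $p\ge0$, the $L$ vectors $t^pv,\dots,t^{p+L-1}v$ lie in $A_{j+1}\cap\Lambda$. We show that they are independent modulo $A_j+t^{2L}\Lambda$.

Suppose a nontrivial combination lies in that subspace, and let its lowest term have degree $s$. Apply $t^u$, where
$$u=n-1-s\ \ge\ (p+q-L)-1-(p+L-1)\ =\ q-2L\ \ge\ 0.$$
The result lies in $A_j+t^q\Lambda=A_j$. Its lowest term is a nonzero multiple of $t^{n-1}v$, and all its other terms lie in $A_j$. So $t^{n-1}v\in A_j$, a contradiction. This proves the claim.

Therefore at most $4g-4$ indices $j\in[m,m+N_0)$ satisfy $\rho(c_m,f_j)\ge2L$. By reversal, at most $4g-4$ satisfy $\rho(f_j,c_m)\ge2L$. Since $N_0=8g-7$, some index satisfies neither. ∎

### Step 6. The contradiction

Apply Lemma 5.4 with $m=0$ and with $m=N-N_0$, and write $c'=c_{N-N_0}$. We obtain $i<N_0$ and $j\ge N-N_0$ with
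$$|f_i-c|<2L,\qquad|f_j-c'|<2L.\tag{5.6}$$
Put $G=G_{ij}$. Since $j-i>N-2N_0$, Lemma 5.2 gives
$$-\chi(G)>46(g-1)L.\tag{5.7}$$
We now prove the opposite inequality.

*The boundary of $G$.* The jumps of $c$ and $c'$ are at most $L$. By (5.6), the jumps of $f_i$ and $f_j$ are at most $5L$. A geodesic multicurve has at most $3g-3$ components. So the number of boundary components of $G$ satisfies
$$|\partial G|=\operatorname{wt}(f_i)+\operatorname{wt}(f_j)\le30(g-1)L.$$

*The genus of $G$.* Let $z$ be a mod 2 cycle in the interior of $G$, with class $[z]\in H_1(P_{ij};\mathbb F_2)=H$. Let $e\in H$ be any class carried by $\{c\ge2L\}$. By (3.1), it is also carried by $\{c'\ge2L\}$. By (5.6), it has representatives in both $\tilde\Sigma_i\cap\{\theta>0\}$ and $\tilde\Sigma_j\cap\{\theta>0\}$. These cobound a chain $S\subset P_{ij}$, and (Link) gives
$$[z]\cdot e=z\cdot S=0.$$
The same argument applies to classes carried by $\{c<-2L\}$.

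The subsurfaces $\{c\ge2L\}$ and $\{c<-2L\}$ are disjoint, and each has one end. By Lemma 3.3, $[z]$ is carried by
$$Y=\{-2L\le c<2L\}.$$
Here $-\chi(Y)=8(g-1)L$, and every component of $Y$ has negative Euler characteristic. Hence $b_1(Y)\le16(g-1)L$. So the map $H_1(G;\mathbb F_2)\to H$ has rank at most $16(g-1)L$.

The map
$$H_1(G;\mathbb F_2)\to H_1(F\times\{0\};\mathbb F_2)\cong H_1(\tilde M;\mathbb F_2)$$
factors through $H$. It preserves the intersection form, so its rank is at least twice the total genus of $G$. Therefore
$$-\chi(G)\le2\operatorname{genus}(G)+|\partial G|\le46(g-1)L.$$
This contradicts (5.7) and proves Theorem A. ∎

## 6. Genericity

Call a pair of curves $x,y$ *obstructed* if $X(x,y)$ embeds in no fibered 3-manifold. This property is symmetric and $\mathrm{Mod}$-invariant.

### Proof of Theorem B

We use two known results.

* **[KR, Proposition 2.5]** Let $\mathcal Y$ be obtained from a hyperbolic graph by adding edges. Suppose that geodesics of the original graph joining $\mathcal Y$-adjacent vertices have uniformly bounded diameter in $\mathcal Y$. Then $\mathcal Y$ is hyperbolic.
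* **[Go, Theorem 1.1]** Consider a discrete probability measure on the isometries of a hyperbolic space with basepoint $x$. Suppose the semigroup generated by its support contains two loxodromics with disjoint fixed points. Then for some $\kappa>0$, its random walk satisfies $\mathbb P[d(x,w_nx)\le\kappa n]\le e^{-\kappa n}$.

Let $\mathcal G$ be the infinite normal subgroup in the hypothesis. It contains a pseudo-Anosov element [Iv]. By minimality of the action on $\mathcal{PML}$, it contains independent conjugates $k_1,k_2$ of this element with $\lambda_{k_1}^+\in\mathcal U^+$ and $\lambda_{k_2}^-\in\mathcal U^-$. For large $m$, the element $k=k_1^mk_2^m\in\mathcal G$ is pseudo-Anosov with $\lambda_k^\pm\in\mathcal U^\pm$.

There is therefore $R>0$ with the following property. If $|r_k(x)-r_k(y)|>R$, then some power of $k$ moves one of $x,y$ into $\mathcal U^-$ and the other into $\mathcal U^+$. By Theorem A, such a pair is obstructed.

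Call a geodesic $\sigma$ in $\mathcal C$ *plain* if
$$\operatorname{diam}r_k(w\sigma)\le R+C_k\quad\text{for every }w\in\mathrm{Mod}.$$
Form a graph $\mathcal Y$ on the set of curves by joining the endpoints of every plain geodesic. It has the following properties.

* It contains $\mathcal C$, by Lemma 2.1(1), and $\mathrm{Mod}$ acts on it.
* It is hyperbolic by [KR]. Indeed, subsegments of plain geodesics are plain, and geodesics in $\mathcal C$ with the same endpoints are uniformly close.
* If $x,y$ is not obstructed, then $d_{\mathcal Y}(x,y)\le1$, by Lemma 2.1(2).
* The function $r_k$ is Lipschitz on $\mathcal Y$. Hence $k$ is loxodromic on $\mathcal Y$.

Let $k'\in\mathcal G$ be a conjugate of $k$ sharing no fixed point with it in $\mathcal{PML}$. It is also loxodromic on $\mathcal Y$. The function $r_k$ is bounded on the $k'$-orbit of $o$, and unbounded on both halves of the $k$-orbit. So $k$ and $k'$ have disjoint fixed points in $\partial\mathcal Y$, and [Go] applies.

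If the pair $a,w_nb$ is not obstructed, then $d_{\mathcal Y}(a,w_na)\le1+d_{\mathcal Y}(a,b)$. For large $n$, this event has probability at most $e^{-\kappa n}$. ∎

### Proof of Theorem C

Consider the open set
$$\Omega'=\{\mu\in\mathcal{PML}:\ wa\in\mathcal U^-\text{ and }w\mu\in\mathcal U^+\text{ for some }w\in\mathrm{Mod}\}.$$
By Theorem A, the pair $a,b$ is obstructed for every curve $b\in\Omega'$. We show that $\Omega'$ has full measure.

Identify unit-area quadratic differentials with jointly filling pairs $(\xi,\mu)$ of measured laminations satisfying $i(\xi,\mu)=1$. The Teichmüller flow is $(e^{-s}\xi,e^s\mu)$. Modulo $\mathrm{Mod}$, it is ergodic for a finite, fully supported measure in the Lebesgue class. Also, almost every lamination is filling and uniquely ergodic [Ma, Ve].

Choose such a pair $(\eta^-,\eta^+)$ with $[\eta^\pm]\in\mathcal U^\pm$ and with $\eta^-$ filling and uniquely ergodic. Almost every forward orbit is dense modulo $\mathrm{Mod}$. So for almost every $\mu$ there are $\xi$, elements $w_n\in\mathrm{Mod}$, and times $s_n\to\infty$ such that
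$$w_n(e^{-s_n}\xi,\ e^{s_n}\mu)\to(\eta^-,\eta^+).$$
Now $i(w_na,w_ne^{-s_n}\xi)=e^{-s_n}i(a,\xi)\to0$, and the lengths of the curves $w_na$ are bounded below. So every projective limit of $w_na$ has zero intersection with $\eta^-$, and hence equals $[\eta^-]$. For large $n$ we get $w_na\in\mathcal U^-$ and $[w_n\mu]\in\mathcal U^+$. Thus $[\mu]\in\Omega'$.

Finally, put
$$\Omega_a=\{\mu:\ i(\mu,\xi)>0\text{ for all }\xi\in\mathcal{PML}\setminus\Omega'\}.$$
This set is open by compactness. It contains every filling, uniquely ergodic lamination in $\Omega'$, so it has full measure. Every component of a multicurve in $\Omega_a$ lies in $\Omega'$. This proves the first assertion.

By Mirzakhani's theorem [Mi], the rescaled counting measures on a $\mathrm{Mod}$-orbit of multicurves converge to a positive multiple of the Thurston measure. The complement of $\Omega_a$ is closed and null, so the second assertion follows. ∎

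## References

[CG] A. Casson, C. Gordon, *Reducing Heegaard splittings*, Topology Appl. 27 (1987).

[DT] N. Dunfield, D. Thurston, *A random tunnel number one 3-manifold does not fiber over the circle*, Geom. Topol. 10 (2006), 2431–2499.

[DW] N. Dunfield, W. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).

[FM] B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton Univ. Press, 2012.

[Go] S. Gouëzel, *Exponential bounds for random walks on hyperbolic spaces without moment conditions*, Tunis. J. Math. 4 (2022); arXiv:2102.01408.

[Ha] K. Hartshorn, *Heegaard splittings of Haken manifolds have bounded distance*, Pacific J. Math. 204 (2002).

[He] G. Herrmann, *Sutured manifolds and $\ell^2$-Betti numbers*, Q. J. Math. 74 (2023).

[Ir] I. Irmer, *Geometry of the homology curve complex*, J. Topol. Anal. 4 (2012).

[Iv] N. Ivanov, *Subgroups of Teichmüller modular groups*, Amer. Math. Soc., 1992.

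[Ka] O. Kakimizu, *Finding disjoint incompressible spanning surfaces for a link*, Hiroshima Math. J. 22 (1992).

[Kl] E. Klarreich, *The boundary at infinity of the curve complex and the relative Teichmüller space*, Groups Geom. Dyn. 16 (2022).

[KR] I. Kapovich, K. Rafi, *On hyperbolicity of free splitting and free factor complexes*, Groups Geom. Dyn. 8 (2014); arXiv:1206.3626.

[Li] P. Linnell, *Division rings and group von Neumann algebras*, Forum Math. 5 (1993).

[LMST] C. Leininger, Y. Minsky, J. Souto, S. Taylor, *Weil–Petersson translation length and manifolds with many fibered fillings*, Adv. Math. 376 (2021).

[Lü] W. Lück, *$L^2$-invariants: theory and applications to geometry and K-theory*, Springer, 2002.

[Ma] H. Masur, *Interval exchange transformations and measured foliations*, Ann. of Math. 115 (1982).

[Mi] M. Mirzakhani, *Growth of the number of simple closed geodesics on hyperbolic surfaces*, Ann. of Math. 168 (2008).

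[MM1] H. Masur, Y. Minsky, *Geometry of the complex of curves I: Hyperbolicity*, Invent. Math. 138 (1999).

[MM2] H. Masur, Y. Minsky, *Quasiconvexity in the curve complex*, Contemp. Math. 355 (2004).

[MS] J. Maher, S. Schleimer, *The compression body graph has infinite diameter*, Algebr. Geom. Topol. 21 (2021); arXiv:1803.06065.

[NW] Y. Ni, Z. Wang, *On the fiberedness of surgery 3-manifolds*, arXiv:2606.29268.

[Ve] W. Veech, *The Teichmüller geodesic flow*, Ann. of Math. 124 (1986).

[W1] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).

[W2] F. Waldhausen, *Heegaard-Zerlegungen der 3-Sphäre*, Topology 7 (1968).
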